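\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ztwo}{\mathbb Z_2}
\DeclareMathOperator{\artanh}{artanh}

\title{A Total Curvature Bound for the Boundary of a Minimal M\"obius Strip}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10}

\begin{document}
\begin{abstract}
We show that a minimal surface in $\Real^3$, orientable or not, is a disk whenever its boundary is a smooth simple closed curve of total curvature at most $18\pi/5$. This proves the conjecture of Ekholm, White and Wienholtz that a curve of total curvature at most $3\pi$ bounds no minimal M\"obius strip. In $\Real^n$ we reach the same conclusion up to $3\pi+\pi/n$. The proof uses a level set argument on the sphere of directions, where the comparison is, as in the work of Bernstein and Breiner \cite{BB}, with a marginally stable piece of the catenoid.
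\end{abstract}
\maketitle

\section{Introduction}
The total curvature of a smooth simple closed curve $\Gamma\subset\Real^n$, $n\geq 3$, is
\begin{equation*}
TC(\Gamma)=\int_\Gamma |\kappa|\, ds.
\end{equation*}
By Fenchel's theorem it is at least $2\pi$, with equality only for convex plane curves. One expects a curve of small total curvature to bound only simple minimal surfaces. Here a \emph{minimal surface bounded by $\Gamma$} is a continuous map from a compact connected surface $M$ to $\Real^n$ that is harmonic and weakly conformal in the interior and takes $\partial M$ homeomorphically onto $\Gamma$. We do not assume that $M$ is orientable.

Several results support this expectation. J. C. C. Nitsche \cite{Nitsche} proved that a real analytic curve in $\Real^3$ with $TC(\Gamma)\leq 4\pi$ bounds exactly one minimal disk. For curves that also lie on the boundary of a convex set, W. Meeks \cite{Meeks} and Meeks and S.-T. Yau \cite{MeeksYau} excluded surfaces of other topological types. The \emph{$4\pi$-conjecture} of Meeks, Yau and Nitsche asserts that this extra hypothesis is unnecessary for orientable surfaces -- see \cite{MP}. More recently, T. Ekholm, B. White and D. Wienholtz \cite{EWW} showed that if $\Gamma\subset\Real^n$ is smooth and $TC(\Gamma)\leq 4\pi$, then every minimal surface bounded by $\Gamma$ is smoothly embedded, up to and including the boundary. They also found curves in $\Real^3$ of total curvature less than $4\pi$ that bound minimal M\"obius strips, and they conjectured that there are no such strips when $TC(\Gamma)\leq 3\pi$. This conjecture is recorded in \cite{MP} together with the $4\pi$-conjecture. We know of no earlier explicit bound above $2\pi$ that, by itself, restricts the surface to be a disk.

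In this note we prove the $3\pi$ conjecture, for every topological type and in every codimension. In $\Real^3$ the threshold turns out to be considerably larger. Let $\lambda_*\approx 0.8078$ be the unique solution in $(0,1)$ of
\begin{equation}\label{LambdaEqn}
\lambda\left(a+\artanh\lambda\right)=1,\qquad\text{where } a=\tfrac23-\tfrac12\ln 3>0.
\end{equation}

\begin{thm}\label{MainThm}
Let $\Gamma\subset\Real^n$ be a smooth simple closed curve and let $\Sigma$ be a minimal surface bounded by $\Gamma$. If
\begin{equation*}
TC(\Gamma)\leq 3\pi+\frac{\pi}{n},
\end{equation*}
then $\Sigma$ is a smoothly embedded disk. When $n=3$ the same conclusion holds if
\begin{equation*}
TC(\Gamma)<2\pi(1+\lambda_*)\approx 3.616\,\pi,
\end{equation*}
and in particular if $TC(\Gamma)\leq \frac{18}{5}\pi$.
\end{thm}

Together with the solution of Plateau's problem and Nitsche's theorem, this gives:
\begin{cor}
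A real analytic simple closed curve in $\Real^3$ of total curvature at most $\frac{18}{5}\pi$ bounds exactly one minimal surface, and this surface is an embedded disk.
\end{cor}

Thus the infimum of the total curvatures of smooth curves in $\Real^3$ that bound a minimal M\"obius strip lies in $[2\pi(1+\lambda_*),4\pi)$. We do not determine this infimum. Nor do we settle the $4\pi$-conjecture, on which our argument is silent once $TC(\Gamma)\geq 2\pi(1+\lambda_*)$.

Theorem \ref{MainThm} follows from a statement that involves no curvature assumption. For $\xi\in\Real^n$ let $f_\xi(x)=\xi\cdot x$, and let $\mu$ be the rotationally invariant probability measure on $\Sph^{n-1}$. Set
\begin{equation*}
\mathcal B(\Gamma)=\set{\xi\in\Sph^{n-1}: f_\xi|_\Gamma \text{ has more than two critical points}}.
\end{equation*}
If $\Gamma$ bounds anything other than a disk, then this set is large:

\begin{thm}\label{SecondThm}
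Let $\Sigma\subset\Real^n$ be a smooth, compact, connected, embedded minimal surface with connected boundary $\Gamma$. If $\Sigma$ is not a disk, then
\begin{equation*}
\mu(\mathcal B(\Gamma))>\frac{n+1}{2n}.
\end{equation*}
If in addition $n=3$, then $\mu(\mathcal B(\Gamma))\geq\lambda_*$.
\end{thm}

The later sections are devoted to Theorem \ref{SecondThm}. Assuming it, we deduce Theorem \ref{MainThm}:
\begin{proof}
Under either hypothesis $TC(\Gamma)<4\pi$, so $\Sigma$ is smoothly embedded by \cite{EWW}. Let $N(\xi)$ be the number of critical points of $f_\xi|_\Gamma$. The formula of F\'ary and Milnor \cite{Milnor} reads $TC(\Gamma)=\pi\int N\,d\mu$. For almost every $\xi$ the function $f_\xi|_\Gamma$ is Morse, and then $N(\xi)$ is even. Hence $N\geq 4$ almost everywhere on $\mathcal B(\Gamma)$, and
\begin{equation*}
TC(\Gamma)\geq 2\pi\left(1+\mu(\mathcal B(\Gamma))\right).
\end{equation*}
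If $\Sigma$ were not a disk, Theorem \ref{SecondThm} would contradict the assumed bound.

Finally, the left side of \eqref{LambdaEqn} is increasing in $\lambda$. At $\lambda=\frac45$ it equals $\frac45\left(\frac23+\frac12\ln 3\right)$, which is less than $1$ because $\ln 3<\frac76$. So $\lambda_*>\frac45$.
\end{proof}

Let us describe the method and related work. Bernstein and Breiner \cite{BB} bound the area of a minimal annulus in a slab in three steps. They estimate the length $L$ of the level sets of the height from below. They convert this into an area estimate through the inequality $|A'|\geq L^2/F$, where $F$ is the flux. They then compare with the catenoid, whose marginally stable pieces turn out to be extremal. Their length estimate comes from the convexity theorem of Osserman and Schiffer \cite{OS}, which breaks down at critical levels. So it is of no use on a surface whose topology is unknown.

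Our argument has three similar steps on $\Sph^2$, where the area to be estimated is that of $\mathcal B(\Gamma)$ and the length estimate is isoperimetric. The main task is to find a function whose level sets can be used. We obtain it by adding up the min-max values of $f_\xi$ over the first relative homology of $\Sigma$. This sum is subharmonic in $\xi$, and its even part is positive only in the directions of $\mathcal B(\Gamma)$.

The min-max construction itself is standard. It is also classical that the support function of a minimal surface in $\Real^3$ solves $\Delta u+2u=0$ on the Gauss sphere. Rosenberg and Toubiana \cite{RT} summed support functions over the fibers of the Gauss map, and Barbosa and do Carmo \cite{BdC} related this equation to the area of spherical domains. Among recent works, Tkachev \cite{Tkachev} derives differential inequalities for support functions of sections of minimal surfaces of arbitrary topology, and J. Li and X. Li \cite{LiLi} use critical values of height functions, as functions of the direction, to prove a Minkowski inequality.

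\section{Subharmonicity of the levels of arcs}
In this section and in Section \ref{NoSpanSec}, $\Sigma$ and $\Gamma$ are as in Theorem \ref{SecondThm}, and $\Sigma$ is not a disk. Hence
\begin{equation*}
V=H_1(\Sigma,\Gamma;\Ztwo)
\end{equation*}
has dimension $k\geq 1$. Its dual space is $V^*=H^1(\Sigma,\Gamma;\Ztwo)$.

\subsection{The Level Sum}
An \emph{arc} is a continuous path $\gamma$ in $\Sigma$ with both endpoints on $\Gamma$. The classes $[\gamma]$ of arcs span $V$. Let $h:\Sigma\to(-\infty,\infty]$ be continuous and finite in the interior. For $\phi\in V^*\setminus\set{0}$ put
\begin{equation*}
\ell_\phi(h)=\sup\set{\min_\gamma h : \gamma \text{ is an arc with } \phi([\gamma])=1}.
\end{equation*}
This is finite, because an arc contained in a collar of $\Gamma$ has trivial class. Next define
\begin{equation*}
c_j(h)=\min_{\substack{W\subset V^*\\ \dim W=k-j+1}}\ \max_{\phi\in W\setminus\set{0}}\ell_\phi(h),
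\qquad S(h)=\sum_{j=1}^k c_j(h).
\end{equation*}
Each $c_j(h)$ is one of the finitely many numbers $\ell_\phi(h)$. Adding a bounded function $h'$ to $h$ changes $\ell_\phi$ and $c_j$ by at most $\sup|h'|$. Also $S(th)=tS(h)$ for $t>0$, and $S(0)=0$.

\begin{lem}\label{BasisLem}
The following hold:
\begin{enumerate}
\item\label{BasisOne} If $[\gamma_1],\ldots,[\gamma_k]$ is a basis of $V$, then $\sum_j\min_{\gamma_j}h\leq S(h)$.
\item\label{BasisTwo} Suppose that for each $\phi\neq0$ a class $e_\phi\in V$ with $\phi(e_\phi)=1$ is given. Then there are $\phi_1,\ldots,\phi_k$ such that the $e_{\phi_j}$ form a basis of $V$ and $\ell_{\phi_j}(h)\geq c_j(h)$.
\item\label{BasisThree} $S(h)$ is the supremum of the sums in \eqref{BasisOne}.
\end{enumerate}
\end{lem}
\begin{proof}
For \eqref{BasisOne}, order the arcs so that $\min_{\gamma_j}h$ is non-increasing in $j$. The annihilator of $[\gamma_1],\ldots,[\gamma_j]$ has dimension $k-j$. So every $W$ of dimension $k-j+1$ contains a $\phi$ with $\phi([\gamma_i])=1$ for some $i\leq j$. Thus $c_j(h)\geq\min_{\gamma_j}h$.

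For \eqref{BasisTwo}, suppose that independent classes $e_{\phi_1},\ldots,e_{\phi_{j-1}}$ have been chosen. Their annihilator has dimension $k-j+1$, so it contains some $\phi_j\neq0$ with $\ell_{\phi_j}(h)\geq c_j(h)$. As $\phi_j(e_{\phi_j})=1$, the class $e_{\phi_j}$ is independent of the previous ones.

For \eqref{BasisThree}, apply \eqref{BasisTwo} to the classes of arcs that nearly attain the $\ell_\phi(h)$.
\end{proof}

We will use the following description of $\ell_\phi$. The class $\phi$ determines a double cover $\tilde\Sigma\to\Sigma$ whose boundary is split into two copies $\Gamma_+$ and $\Gamma_-$ of $\Gamma$. An arc has $\phi([\gamma])=1$ exactly when its lifts join $\Gamma_+$ to $\Gamma_-$. We use the same notation for a function on $\Sigma$ and for its lift.

\subsection{Varying the Direction}
The goal of this section is:
\begin{prop}\label{SubharmonicProp}
Let $\beta$ be a smooth function on $\Sigma$ with $\Delta_\Sigma\beta\geq0$. Then $\xi\mapsto S(f_\xi+\beta)$ is subharmonic on $\Real^n$.
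\end{prop}

To avoid degenerate saddles and critical points on $\Gamma$, we first treat strictly subharmonic functions that blow up at the boundary.

\begin{lem}\label{PassLem}
Let $g$ be smooth in the interior of $\Sigma$, with $\Delta_\Sigma g>0$ and $g\to+\infty$ at $\Gamma$. Let $\phi\neq0$. Then there are a class $e\in V$ with $\phi(e)=1$, a constant $C$, and a quadratic polynomial $\Pi$ on $\Real^n$ with
\begin{equation*}
\Pi(0)=\ell_\phi(g),\qquad \Delta\Pi>0,
\end{equation*}
such that for all small $\eta\in\Real^n$ the class $e$ contains an arc on which
\begin{equation*}
g+f_\eta\geq\Pi(\eta)-C|\eta|^3.
\end{equation*}
\end{lem}
\begin{proof}
Set $c=\ell_\phi(g)$ and $U=\set{g>c}\subset\tilde\Sigma$. Let $U_\pm$ be the component of $U$ containing $\Gamma_\pm$. By the definition of $c$, $U_+\neq U_-$. Since $g$ has no interior local maximum, $U$ has no other components, and $\set{g\geq c}=\overline{U}_+\cup\overline{U}_-$.

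These two closures must meet. Otherwise they have disjoint open neighborhoods, and on the compact set that remains $g\leq c-\epsilon$ for some $\epsilon>0$. Every path from $\Gamma_+$ to $\Gamma_-$ meets this set, contrary to the definition of $c$.

Fix $p\in\overline{U}_+\cap\overline{U}_-$. It is an interior point with $g(p)=c$. It is also a critical point of $g$, because a regular point has a neighborhood whose intersection with $U$ is connected. Choose normal coordinates $(r,s)$ at $p$ in which the Hessian of $g$ at $p$ is diagonal, with eigenvalues $\lambda_1\geq\lambda_2$. Then $\lambda_1+\lambda_2>0$, and so $\lambda_1>0$.

Pick $\rho>0$ so that $g_{rr}\geq\lambda_1/2$ for $|r|,|s|\leq\rho$. Then $g(\pm\rho,0)>c$. Hence, for some $\rho'\in(0,\rho)$, the two sides $\set{r=\pm\rho}$ of the rectangle
\begin{equation*}
R=\set{|r|\leq\rho,\ |s|\leq\rho'}
\end{equation*}
lie in $U$. As $g$ is convex in $r$, each point of $U\cap R$ is joined within $U$ to one of these sides by a segment on which $s$ is constant. Both $U_+$ and $U_-$ meet $R$. Therefore one side lies in $U_+$ and the other in $U_-$.

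Join the first side to $\Gamma_+$ and the second to $\Gamma_-$ by fixed paths in $U$. On these paths and on the two sides, $g\geq c+\epsilon$ for some $\epsilon>0$. For $|s|\leq\rho'$, let $\gamma_s$ be the path from $\Gamma_+$ to $\Gamma_-$ that follows the fixed paths and the sides, and crosses $R$ along the segment at height $s$. The $\gamma_s$ project to arcs in a single class $e$, and $\phi(e)=1$.

Let $x(r,s)\in\Real^n$ be the position vector. Put $\eta_1=\eta\cdot x_r(0,0)$ and $\eta_2=\eta\cdot x_s(0,0)$, and take $s=\eta_2/\lambda_1$. For small $\eta$, the function $G(r)=g(r,s)+\eta\cdot x(r,s)$ satisfies $G''\geq\lambda_1/4$ and $G'(0)=O(|\eta|)$. So its minimum is attained at some $r=O(|\eta|)$. At that point
\begin{align*}
G(r)&=c+\eta\cdot x(0,0)+\eta_1r+\eta_2s+\tfrac12\lambda_1r^2+\tfrac12\lambda_2s^2+O(|\eta|^3)\\
&\geq\Pi(\eta)-C|\eta|^3,
\end{align*}
where
\begin{equation*}
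\Pi(\eta)=c+\eta\cdot x(0,0)-\frac{\eta_1^2}{2\lambda_1}+\left(\frac1{\lambda_1}+\frac{\lambda_2}{2\lambda_1^2}\right)\eta_2^2.
\end{equation*}
On the rest of $\gamma_s$ we have $g+f_\eta\geq c+\epsilon/2\geq\Pi(\eta)$ for small $\eta$. Finally, $x_r(0,0)$ and $x_s(0,0)$ are orthonormal, so
\begin{equation*}
\Delta\Pi=-\frac1{\lambda_1}+\frac2{\lambda_1}+\frac{\lambda_2}{\lambda_1^2}=\frac{\lambda_1+\lambda_2}{\lambda_1^2}>0.\qedhere
\end{equation*}
\end{proof}

We can now prove Proposition \ref{SubharmonicProp}:
\begin{proof}
Let $\tau$ solve $\Delta_\Sigma\tau=-1$ with $\tau=0$ on $\Gamma$. Then $\tau>0$ in the interior and $\nabla\tau\neq0$ on $\Gamma$. Moreover,
\begin{equation*}
\Delta_\Sigma\frac1\tau=\frac1{\tau^2}+\frac{2|\nabla\tau|^2}{\tau^3}>0.
\end{equation*}
For $\delta>0$ put $S_\delta(\xi)=S(f_\xi+\beta+\delta/\tau)$. These functions are Lipschitz in $\xi$, with a constant independent of $\delta$.

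Fix $\xi$. Since $\Sigma$ is minimal, $f_\xi$ is harmonic, so Lemma \ref{PassLem} applies to $g=f_\xi+\beta+\delta/\tau$. For each $\phi\neq0$ it provides a class $e_\phi$ and a polynomial $\Pi_\phi$. Choose $\phi_1,\ldots,\phi_k$ as in Lemma \ref{BasisLem}\eqref{BasisTwo}. Then Lemma \ref{BasisLem}\eqref{BasisOne} gives, for small $\eta$,
\begin{equation*}
S_\delta(\xi+\eta)\geq\sum_j\Pi_{\phi_j}(\eta)-C|\eta|^3,
\qquad\text{while}\qquad \sum_j\Pi_{\phi_j}(0)\geq S_\delta(\xi).
\end{equation*}
As $\Delta\Pi_{\phi_j}>0$, the mean of $S_\delta$ over every sufficiently small sphere centered at $\xi$ exceeds $S_\delta(\xi)$. This holds at every $\xi$, so $S_\delta$ is subharmonic.

It remains to let $\delta\to0$. Write $h=f_\xi+\beta$. Clearly $\ell_\phi(h+\delta/\tau)\geq\ell_\phi(h)$. For small $t>0$, the set $\set{\tau\leq t}\subset\tilde\Sigma$ consists of two collars, one of $\Gamma_+$ and one of $\Gamma_-$, foliated by gradient lines of $\tau$. Any path from $\Gamma_+$ to $\Gamma_-$ has a subpath in $\set{\tau\geq t}$ that joins one collar to the other. Extending this subpath along gradient lines shows that
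\begin{equation*}
\ell_\phi(h)\geq\ell_\phi(h+\delta/\tau)-\frac\delta t-\omega(t).
\end{equation*}
Here $\omega(t)$ is the largest oscillation of $h$ on a gradient line in the collars. Letting $\delta\to0$ and then $t\to0$ gives $\ell_\phi(h+\delta/\tau)\to\ell_\phi(h)$. Hence $S_\delta(\xi)\to S(f_\xi+\beta)$ for each $\xi$. The uniform Lipschitz bound makes the convergence locally uniform, so the limit is subharmonic.
\end{proof}

\section{The Area Bound on the Sphere}
We next estimate the area of the support of an even subsolution. Recall that $u$ is \emph{even} if $u(-\xi)=u(\xi)$.

\begin{prop}\label{AreaProp}
Let $u\geq0$ be an even Lipschitz function on $\Sph^{n-1}$, not identically zero, with
\begin{equation}\label{RayleighEqn}
\int|\nabla u|^2\,d\mu\leq(n-1)\int u^2\,d\mu.
\end{equation}
Then $v=\mu(\set{u>0})$ satisfies $v>\frac{n+1}{2n}$. If $n=3$, then $v\geq\lambda_*$.
\end{prop}

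The first assertion needs only the spherical form of Wirtinger's inequality. For the second we use the length bound of Lemma \ref{IsoLem}, which is expressed through the function
\begin{equation}\label{ProfileEqn}
P(s)=\begin{cases}s(2-s),&0\leq s\leq\frac12,\\ 1-s^2,&\frac12\leq s\leq1.\end{cases}
\end{equation}
Observe that $P$ is continuous and that $P(s)/s$ is decreasing.

\begin{proof}
An even function is orthogonal to the spherical harmonics of degree one, and those of degree two have eigenvalue $2n$. Writing $\bar u=\int u\,d\mu$, we get from \eqref{RayleighEqn} that
\begin{equation*}
2n\left(\int u^2\,d\mu-\bar u^2\right)\leq(n-1)\int u^2\,d\mu.
\end{equation*}
That is, $(n+1)\int u^2\,d\mu\leq2n\bar u^2$. By the Cauchy-Schwarz inequality, $\bar u^2\leq v\int u^2\,d\mu$. This inequality is strict unless $u$ is constant on $\set{u>0}$, in which case $v=1$ by continuity. In either case $v>\frac{n+1}{2n}$.

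Now let $n=3$ and suppose that $v<\lambda_*$. Fix $\sigma>1$ with $\sigma v<\lambda_*$. With $a$ as in \eqref{LambdaEqn}, define the comparison function
\begin{equation*}
J(s)=\begin{cases}1-s,&0\leq s\leq\frac12,\\ \frac34\left(1-s(a+\artanh s)\right),&\frac12\leq s<1.\end{cases}
\end{equation*}
Since $a+\artanh\frac12=\frac23$, both formulas give $J(\frac12)=\frac12$ and $J'(\frac12)=-1$. Direct differentiation shows that $(PJ')'+2J=0$ on both intervals. Also $J>0$ on $[0,\lambda_*)$. Therefore $q=-PJ'/J$ is locally Lipschitz on $[0,\lambda_*)$, vanishes at $0$, and satisfies $q'=2+q^2/P$. Put $Q(s)=q(\sigma s)$. As $P(\sigma s)\leq\sigma P(s)$,
\begin{equation}\label{RiccatiEqn}
Q(0)=0,\qquad Q'\geq2\sigma+\frac{Q^2}{P}\quad\text{almost everywhere on }(0,v).
\end{equation}

Let $w\geq0$ be a smooth even function with $\mu(\set{w>0})\leq v$. For a regular value $t\in(0,\max w)$, introduce the area, length and flux
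\begin{equation*}
A(t)=\mu(\set{w>t}),\qquad L(t)=\mathcal H^1(\set{w=t}),\qquad F(t)=\int_{\set{w=t}}|\nabla w|\,d\mathcal H^1.
\end{equation*}
We use the same formula for $A(t)$ at all $t>0$. As in \cite[Section 3]{BB}, the co-area formula and the Cauchy-Schwarz inequality give
\begin{equation*}
-4\pi A'(t)=\int_{\set{w=t}}\frac{d\mathcal H^1}{|\nabla w|}\geq\frac{L(t)^2}{F(t)}.
\end{equation*}
By Lemma \ref{IsoLem}, $L^2\geq16\pi^2P(A)$. Consequently
\begin{equation}\label{FluxEqn}
\frac{F}{4\pi}\geq\frac{P(A)}{-A'}\geq2t\,Q(A)-t^2\frac{Q(A)^2}{P(A)}(-A'),
\end{equation}
where the second step is the inequality of arithmetic and geometric means.

We integrate \eqref{FluxEqn} over the regular values, which form an open set of full measure in $(0,\max w)$. The left side integrates to $\int|\nabla w|^2d\mu$. Let $w^*$ be the decreasing rearrangement of $w$ on $(0,v)$. Fubini's theorem gives
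\begin{equation*}
\int_0^{\max w}2t\,Q(A(t))\,dt=\int_0^v(w^*)^2Q'\,ds.
\end{equation*}
On the set of regular values $A$ is injective and $w^*(A(t))=t$. So the substitution $s=A(t)$ bounds the integral of the subtracted term in \eqref{FluxEqn} by $\int_0^v(w^*)^2Q^2/P\,ds$. With \eqref{RiccatiEqn} we conclude that
\begin{equation}\label{ComparisonEqn}
\int|\nabla w|^2\,d\mu\geq2\sigma\int_0^v(w^*)^2\,ds=2\sigma\int w^2\,d\mu.
\end{equation}

Mollifying $\max(u-\epsilon,0)$ with a rotationally invariant kernel of small support produces functions $w$ of this kind that converge to $u$ in $H^1$. Hence \eqref{ComparisonEqn} holds for $u$, which contradicts \eqref{RayleighEqn}.
\end{proof}

\begin{rem}
Under the substitution $s=\tanh x_3$, the second formula for $J$ becomes a multiple of $1-(x_3+a)\tanh x_3$. This is the Jacobi field of the catenoid $\set{x_1^2+x_2^2=\cosh^2x_3}$ generated by dilations about $(0,0,-a)$. So $\lambda_*$ is determined by the upper boundary circle of one of the marginally stable pieces described in \cite[Section 4]{BB}.

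The symmetric marginally stable piece corresponds to $a=0$. Its Gauss image is the band $\set{|\xi_3|<\lambda_0}$, where $\lambda_0\approx0.8336$ is the constant that appears in \cite{BB}. This band has measure $\lambda_0$, and the function $1-\xi_3\artanh\xi_3$ on it, extended by zero, satisfies \eqref{RayleighEqn}. Therefore $\lambda_*$ cannot be replaced in Proposition \ref{AreaProp} by any number larger than $\lambda_0$.
\end{rem}

\section{Non-existence result}\label{NoSpanSec}
We return to the surface $\Sigma$ and write $S(\xi)$ for $S(f_\xi)$. This function is Lipschitz and positively homogeneous of degree one. By Proposition \ref{SubharmonicProp} it is subharmonic. We need two more facts about it. The first is topological.

\begin{lem}\label{VanishLem}
If $\xi\in\Sph^{n-1}\setminus\mathcal B(\Gamma)$, then $S(\xi)+S(-\xi)\leq0$.
\end{lem}
\begin{proof}
As $\Gamma$ is connected, the natural map $H_1(\Sigma;\Ztwo)\to V$ is an isomorphism. Its inverse sends the class of an arc $\gamma$ to the class of the loop $\hat\gamma$ obtained by closing $\gamma$ along any path in $\Gamma$. By Poincar\'e-Lefschetz duality, the intersection pairing between $H_1(\Sigma;\Ztwo)$ and $V$ is non-degenerate.

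Let $\gamma_1,\ldots,\gamma_k$ and $\gamma_1',\ldots,\gamma_k'$ be two families of arcs, each representing a basis of $V$. The matrix of intersection numbers $\hat\gamma_i\cdot\gamma_j'$ is invertible over $\Ztwo$. So some term in the expansion of its determinant is non-zero, and after reordering we have $\hat\gamma_i\cdot\gamma_i'=1$ for all $i$.

We claim that $\min_{\gamma_i}f_\xi\leq\max_{\gamma_i'}f_\xi$. If not, there is a $c$ with $\gamma_i\subset\set{f_\xi>c}$ and $\gamma_i'\subset\set{f_\xi<c}$. Since $f_\xi|_\Gamma$ has only two critical points, $\Gamma\cap\set{f_\xi>c}$ is connected. We may therefore take $\hat\gamma_i\subset\set{f_\xi>c}$. This loop is disjoint from $\gamma_i'$, which is impossible.

Summing over $i$ gives
\begin{equation*}
\sum_i\min_{\gamma_i}f_\xi+\sum_i\min_{\gamma_i'}f_{-\xi}\leq0,
\end{equation*}
and the lemma follows from Lemma \ref{BasisLem}\eqref{BasisThree}.
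\end{proof}

The second fact ensures that our subsolution is not trivial.

\begin{lem}\label{NonlinearLem}
The function $\xi\mapsto S(\xi)$ is not linear.
\end{lem}
\begin{proof}
We begin by differentiating $S$ at a generic direction. In this proof, a critical point of a smooth function $h$ on $\Sigma$ means a critical point of $h$ or of $h|_\Gamma$.

Each $\ell_\phi(h)$, and hence each $c_j(h)$, is a critical value of $h$. Indeed, if $c$ is not a critical value, then the flow of a suitable vector field tangent to $\Gamma$ carries $\set{h\geq c-\epsilon}$ into $\set{h\geq c+\epsilon}$ and preserves the classes of arcs. So $c\neq\ell_\phi(h)$.

By Sard's theorem, for almost every $\xi$ the differential of $f_\xi$ on $\Sigma$ does not vanish at any point of $\Gamma$, and all critical points are non-degenerate. Near such a $\xi$, each critical value is a smooth function of $\xi$ whose gradient is the corresponding critical point. As $\Sigma$ is embedded, it follows that for almost every $\xi$ distinct critical points have distinct values. For these $\xi$, let $p_j(\xi)$ be the critical point with value $c_j(f_\xi)$.

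If $\beta$ is smooth, then $c_j(f_\xi+\epsilon\beta)$ is a critical value that depends continuously on $\epsilon$. For small $\epsilon$ it must be the value at the continuation of $p_j(\xi)$. Hence
\begin{equation}\label{DerivativeEqn}
\lim_{\epsilon\searrow0}\frac{S(f_\xi+\epsilon\beta)-S(f_\xi)}{\epsilon}=\sum_{j=1}^k\beta(p_j(\xi)).
\end{equation}

Now suppose that $S(\xi)$ is linear. Fix $y\in\Real^n$ and take $\beta=\exp f_y$, so that $\Delta_\Sigma\beta\geq0$. By Proposition \ref{SubharmonicProp}, the function
\begin{equation*}
w(\xi)=S(f_\xi+\beta)-S(f_\xi)
\end{equation*}
is subharmonic on $\Real^n$. It is also bounded, since $|w|\leq k\max\beta$. For any $\xi$, the mean of $w$ over the ball $B_R(\xi)$ is at least $w(\xi)$, and it differs from the mean over $B_R(0)$ by $O(1/R)$. So the mean of $w$ over $B_R(0)$ tends to $\sup w$ as $R\to\infty$.

By homogeneity, the quotient in \eqref{DerivativeEqn} equals $w(\xi/\epsilon)$. Its limit is therefore at most $\sup w$. By dominated convergence, this limit has mean $\sup w$ over $B_1(0)$. Thus
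\begin{equation*}
\sum_{j=1}^k e^{y\cdot p_j(\xi)}=\sup w\qquad\text{for almost every }\xi\in B_1(0).
\end{equation*}
Apply this to a countable dense set of $y$. We find that the function $y\mapsto\sum_je^{y\cdot p_j(\xi)}$ is the same for almost all $\xi\in B_1(0)$. Distinct exponentials are linearly independent, so the finite set $\set{p_1(\xi),\ldots,p_k(\xi)}$ is also the same for almost all such $\xi$. However, a given point of $\Sigma$ is critical for $f_\xi$ only when $\xi$ lies in a proper subspace of $\Real^n$. This is a contradiction.
\end{proof}

We now prove Theorem \ref{SecondThm}:
\begin{proof}
Set
\begin{equation*}
u(\xi)=\max\left(S(\xi)+S(-\xi),\,0\right).
\end{equation*}
This function is even, non-negative, Lipschitz, subharmonic and homogeneous of degree one.

It does not vanish identically. If it did, the subharmonic function $S(\xi)+S(-\xi)$ would attain its maximum at the origin and so would be zero. Then $S(\xi)=-S(-\xi)$ would be both subharmonic and superharmonic. A harmonic function on $\Real^n$ that is homogeneous of degree one is linear, so this contradicts Lemma \ref{NonlinearLem}.

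In polar coordinates, the subharmonicity of $u$ says that
\begin{equation*}
\Delta_{\Sph^{n-1}}u+(n-1)u\geq0
\end{equation*}
in the weak sense. Testing this inequality with $u$ itself gives \eqref{RayleighEqn}. By Lemma \ref{VanishLem}, $\set{u>0}\cap\Sph^{n-1}\subset\mathcal B(\Gamma)$. The theorem now follows from Proposition \ref{AreaProp}.
\end{proof}

\appendix
\section{An isoperimetric lemma}
The length bound used above is the isoperimetric inequality of the projective plane, lifted to $\Sph^2$. It is known -- see \cite{HHM}. We include a short proof that starts from the classical inequality on the sphere.

\begin{lem}\label{IsoLem}
Let $U\subset\Sph^2$ be a smooth open set with $U=-U$ and $0<\mu(U)<1$. Then, with $P$ as in \eqref{ProfileEqn},
\begin{equation*}
\mathcal H^1(\partial U)^2\geq16\pi^2P(\mu(U)).
\end{equation*}
\end{lem}
\begin{proof}
Let $C$ be a component of $\partial U$. We first note that $C\neq-C$. Otherwise the antipodal map, which preserves $U$, would preserve each of the two closed disks bounded by $C$, and so would have a fixed point.

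Let $D_C$ be the closed disk bounded by $C$ that does not contain $-C$. It is disjoint from $D_{-C}=-D_C$, so $b_C=2\mu(D_C)<1$. The isoperimetric inequality on $\Sph^2$ gives
\begin{equation*}
\mathcal H^1(C)+\mathcal H^1(-C)\geq4\pi I(b_C),\qquad I(b)=\sqrt{b(2-b)}.
\end{equation*}

No two of the disks $D_C$ cover the sphere, as each has measure less than $\frac12$. Hence any two are nested or disjoint, and the complement of their union is connected. This complement misses $\partial U$. So the disks cover either $U$ or its complement. Choosing one curve from each antipodal pair, we obtain
\begin{equation*}
\sum b_C\geq m=\min\left(\mu(U),1-\mu(U)\right).
\end{equation*}
The function $I$ is concave and increasing on $[0,1]$, and $I(0)=0$. Therefore $\sum I(b_C)\geq I(m)$. Since $I(m)^2=P(\mu(U))$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BdC} J. L. Barbosa and M. do Carmo, \emph{On the size of a stable minimal surface in $R^3$}, Amer. J. Math. \textbf{98} (1976), 515--528.

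\bibitem{BB} J. Bernstein and C. Breiner, \emph{A variational characterization of the catenoid}, Calc. Var. Partial Differential Equations \textbf{49} (2014), 215--232.

\bibitem{EWW} T. Ekholm, B. White, and D. Wienholtz, \emph{Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$}, Ann. of Math. (2) \textbf{155} (2002), 209--234.

\bibitem{HHM} H. Howards, M. Hutchings, and F. Morgan, \emph{The isoperimetric problem on surfaces}, Amer. Math. Monthly \textbf{106} (1999), 430--439.

\bibitem{LiLi} J. Li and X. Li, \emph{Minkowski inequality for $(n-1)$-convex hypersurfaces}, arXiv:2612.04335.

\bibitem{Meeks} W. H. Meeks III, \emph{Uniqueness theorems for minimal surfaces}, Illinois J. Math. \textbf{25} (1981), 318--336.

\bibitem{MP} W. H. Meeks III and J. P\'erez, \emph{A survey on classical minimal surface theory}, University Lecture Series, vol. 60, Amer. Math. Soc., Providence, RI, 2012.

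\bibitem{MeeksYau} W. H. Meeks III and S.-T. Yau, \emph{The existence of embedded minimal surfaces and the problem of uniqueness}, Math. Z. \textbf{179} (1982), 151--168.

\bibitem{Milnor} J. W. Milnor, \emph{On the total curvature of knots}, Ann. of Math. (2) \textbf{52} (1950), 248--257.

\bibitem{Nitsche} J. C. C. Nitsche, \emph{A new uniqueness theorem for minimal surfaces}, Arch. Rational Mech. Anal. \textbf{52} (1973), 319--329.

\bibitem{OS} R. Osserman and M. Schiffer, \emph{Doubly-connected minimal surfaces}, Arch. Rational Mech. Anal. \textbf{58} (1975), 285--307.

\bibitem{RT} H. Rosenberg and E. Toubiana, \emph{Complete minimal surfaces and minimal herissons}, J. Differential Geom. \textbf{28} (1988), 115--132.

\bibitem{Tkachev} V. G. Tkachev, \emph{Support functions of sections of $p$-minimal tubes}, arXiv:2611.29625.
\end{thebibliography}

\end{document}
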